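\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand\Q{\mathbb Q}
\newcommand\Z{\mathbb Z}
\newcommand\C{\mathbb C}
\newcommand\F{\mathbb F}
\newcommand\sA{\mathcal A}
\newcommand\sD{\mathcal D}
\newcommand\sF{\mathcal F}
\newcommand\sP{\mathcal P}
\newcommand\sU{\mathcal U}
\newcommand\sV{\mathcal V}
\newcommand\tG{\widetilde G}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\diag}{diag}
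\renewcommand{\labelenumi}{\textup{(\roman{enumi})}}

\title{Finite rings, big monodromy and the regular inverse Galois problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $R$ be any finite ring, commutative or not. We show that $\GL_n(R)$ is the Galois group of a regular extension of $\Q(t)$ for all large $n$, where $n$ is taken even if $R$ has even order. If $R$ is commutative of odd order, the same holds for $\Sp_{2n}(R)$, for $\GSp_{2n}(R)$ and for all groups in between. The underlying Galois representations come from the torsion of families of Jacobians over rational varieties.
\end{abstract}

\section{Introduction}

Let $R$ be a finite ring. This paper constructs families of Galois representations with coefficients in $R$ which are parametrized by rational varieties over $\Q$ and whose monodromy is as large as possible. Recall that a finite group is \emph{regular over $\Q$} if it is the Galois group of an extension of $\Q(t)$ in which $\Q$ is algebraically closed. Such a group occurs as a Galois group over every number field, in infinitely many linearly disjoint ways.

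Our starting point is the work of Arias-de-Reyna and Kappen \cite{AK}. Aiming at the tame inverse Galois problem over $\Q$, they produce abelian varieties whose $\ell$-torsion representation is tame with image $\GSp_{2n}(\F_\ell)$, at the price of an extension of the ground field. Later constructions with hyperelliptic Jacobians work over $\Q$ itself, see \cite{AD} for surjectivity and \cite{BD} for tameness. Behind these results lies a broader question: which finite groups can be reached through the torsion of abelian varieties without enlarging the ground field?

For classical groups of large rank over finite \emph{fields}, many regular realizations are known, by work of V\"olklein \cite{Vo}, Thompson and V\"olklein \cite{TV}, and Dettweiler and Reiter \cite{DR1}; see also \cite{MM}, and \cite{Ne} for recent realizations over $\Q$. Dettweiler and Reiter \cite{DR2} moreover treat $\SL_n$ over the ring of integers of an unramified $\ell$-adic field. In these works the coefficient ring is a quotient of a ring of algebraic integers. For a general finite ring, the kernel of reduction modulo the radical is a nilpotent group which can be arbitrarily complicated. Over a number field, split extensions with nilpotent kernel are handled by Shafarevich's theorem (cf.\ \cite{NSW} Chap.\ IX \S 6). Over $\Q(t)$ the analogous statement is available for abelian kernels, but it is not even known whether every $p$-group is regular over $\Q$.

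We show that in large rank the coefficient ring may be arbitrary.

\begin{thm}\label{mainthm}
For every finite ring $R$ there is an integer $n_0$ such that the following holds for all $n\geq n_0$.
\begin{enumerate}
\item The group $\GL_n(R)$ is regular over $\Q$, provided that $n$ is even or $|R|$ is odd.
\item If $R$ is commutative and $|R|$ is odd, then every group $H$ with $\Sp_{2n}(R)\subseteq H\subseteq\GSp_{2n}(R)$ is regular over $\Q$.
\end{enumerate}
\end{thm}

For instance, $R$ may be any finite quotient of $\Z[t_1,\dots,t_s]$ or of a free associative algebra, a ring of triangular matrices, or the group ring $\F_p[P]$ of any finite group $P$. Part (i) says equivalently that for every finite module $W$ over any ring, $\Aut(W^n)$ is regular over $\Q$ for large $n$, with the same parity condition. To our knowledge, the theorem is new already for a general finite local commutative $\F_p$-algebra.

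Let us be clear about what is not proved. We obtain no control of ramification, so the theorem does not solve the \emph{tame} inverse Galois problem for these groups. Also, $n_0$ depends on $R$.

The paper is organized as follows. Section \ref{gensec} contains two criteria for a subgroup of $\GL_n(R)$ to be large. In Section \ref{toolsec} we study the action of Dehn twists on the cohomology of a surface, and we determine enough of the braids that occur in a complete linear system. In Section \ref{existsec} we construct the families, and Section \ref{proofsec} contains the proof of Theorem \ref{mainthm} and some questions. Two matrix computations are placed in the appendix.

Here is the strategy. We do not try to realize the ring $R$ on the projective line. Instead we take a local system of free $R$-modules with large monodromy on a curve $C/\Q$ of uncontrolled genus, which is easy to find. We twist it by the square or cube root of a function $f$ that runs through a large linear system. Only $f$ varies, so the parameter space is rational, and our representation is the first cohomology of the twisted system. Two zeros of $f$ with opposite monodromy give a vanishing cycle. Joining two such pairs by a band that travels along an arbitrary path of $C$ transfers the monodromy of the fixed local system, and with it the whole ring $R$, into the entries of elementary matrices. This works directly over $R$, and it needs no classification of subgroups.

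Several ingredients have well-known sources. Families of twists by functions on a fixed curve were studied by Katz \cite{Ka} and, modulo $\ell$, by Hall \cite{Ha}. The use of parabolic cohomology in the inverse Galois problem is developed in \cite{DR1} and \cite{DW}. Generating large groups by Eichler transformations that come from Dehn twists is the method of Looijenga \cite{Lo} for Prym representations; see \cite{LLS} and \cite{Ra} for related theorems on big monodromy. Lemma \ref{braidlem} is a variant of a result of Dolgachev and Libgober \cite{DL}.

\section{Generation of linear and symplectic groups}\label{gensec}

Rings are associative with $1\neq0$, and $R$-modules are right modules. Throughout, $R$ is a finite ring and $J$ is its Jacobson radical. By the Krull--Schmidt theorem, finitely generated stably free $R$-modules are free. We write $E_n(R)$ for the group generated by the elementary matrices. We will use the following facts on semilocal rings (cf.\ \cite{Ba} Chap.\ V \S 9 and \cite{HO}).

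\begin{thm}\label{kthm}
For $n\geq3$, the natural map $\GL_n(R)/E_n(R)\to K_1(R)$ is bijective, and $R^\times\to K_1(R)$ is surjective. If $R$ is commutative, then $\det:K_1(R)\to R^\times$ is bijective, and $\Sp_{2n}(R)$ is generated by its root subgroups.
\end{thm}

Let $V$ and $M$ be free $R$-modules of ranks $m\geq1$ and $n>2m$. Two pairs of linear maps $\alpha_s:V\to M$, $\beta_s:M\to V$ ($s=1,2$) are called \emph{linked} if
\[
\beta_1\alpha_1=\beta_2\alpha_2=0\quad\text{and}\quad\beta_1\alpha_2,\ \beta_2\alpha_1\in\GL(V).
\]
In this situation
\[
M=\alpha_1V\oplus\alpha_2V\oplus M_0,\qquad \ker\beta_s=\alpha_sV\oplus M_0,
\]
where $M_0=\ker\beta_1\cap\ker\beta_2$ is free and nonzero. We fix such data.

\begin{prop}\label{lincrit}
Let $\Gamma\subseteq\GL(M)$ be a subgroup. Assume that for $s=1,2$ it contains $1+\lambda\beta_s$ for all linear $\lambda:V\to\ker\beta_s$, and $1+\alpha_s\lambda'$ for all linear $\lambda':M\to V$ with $\lambda'\alpha_s=0$. Then $\Gamma\supseteq E_n(R)$.
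\end{prop}

\begin{proof}
Choose a basis of $M$ adapted to the three summands. The hypothesis provides every elementary matrix $e_{ij}(a)$ for which $i$ and $j$ belong to different summands. If $i\neq j$ belong to the same summand, then $e_{ij}(a)=[e_{il}(a),e_{lj}(1)]$ for any $l$ in another one.
\end{proof}

Now let $R$ be commutative of odd order, and let $M$ carry a perfect alternating form for which $\ker\beta_s=(\alpha_sV)^\perp$. Let $Q_s\subseteq\Sp(M)$ be the subgroup acting trivially on $\alpha_sV$ and on $\ker\beta_s/\alpha_sV$. The rule $g\mapsto g-1$ defines a homomorphism
\[
q_s:Q_s\longrightarrow\Hom_R(M/\ker\beta_s,\ \ker\beta_s/\alpha_sV).
\]

\begin{prop}\label{spcrit}
Let $\Gamma\subseteq\GL(M)$ be a subgroup such that $q_s$ is surjective on $\Gamma\cap Q_s$ for $s=1,2$. Then $\Gamma\supseteq\Sp(M)$.
\end{prop}

\begin{proof}
For orthogonal vectors $y,w\in M$, consider the symplectic map
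\[
E(y,w):z\longmapsto z+\langle y,z\rangle w+\langle w,z\rangle y .
\]
If $y,y'$ are orthogonal to each other and to $w,w'$, and if $\langle w,w'\rangle=1$, then multiplying out gives
\begin{equation}\label{comm}
[E(y,w),E(y',w')]=E(y,y').
\end{equation}
The kernel of $q_s$ is central in $Q_s$, so $\Gamma$ contains all commutators of $Q_s$. As $2$ is invertible, this kernel is generated by the $E(y,y')$ with $y,y'\in\alpha_sV$. These are commutators in $Q_s$, by (\ref{comm}) with $w,w'\in M_0$. Hence $Q_1,Q_2\subseteq\Gamma$.

Choose a symplectic basis adapted to the three summands. The root subgroups consist of the $E(y,y')$ where $y,y'$ are multiples of orthogonal basis vectors. Such an element lies in $Q_1$ or $Q_2$, except in two cases. If $y,y'\in M_0$, we apply (\ref{comm}) with $w\in\alpha_1V$ and $w'\in\alpha_2V$. If $y\in\alpha_1V$ and $y'\in\alpha_2V$, or conversely, we apply it with $w,w'\in M_0$. Theorem \ref{kthm} finishes the proof.
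\end{proof}

\section{Topological tools}\label{toolsec}

\subsection{Coefficients and parabolic cohomology}\label{coeffsec}

We treat three cases at once. In each of them we fix a free $R$-module $V$ of rank $m$, groups $G\subseteq\tG\subseteq\GL(V)$, and an element $u\in G$ of order $r$.

\begin{description}
\item[Case I.] $|R|$ is odd. Here $V=R^4$, $G=\tG=\GL_4(R)$ and $u=-1$, so $m=4$ and $r=2$.
\item[Case II.] $|R|$ is a power of $2$. Put $R[\omega]=R\otimes_\Z\Z[\omega]$, where $\omega^2+\omega+1=0$. Here $V=R[\omega]^4$ and $G=\tG=\GL_4(R[\omega])\rtimes\langle\tau\rangle$, where $\tau$ acts on each coordinate by $\omega\mapsto\omega^2$. We take $u=\omega$, so $m=8$ and $r=3$.
\item[Case III.] $R$ is commutative and $|R|$ is odd. Here $V=R^4\oplus R^4$ with its split symmetric form, $G$ is the orthogonal group, $\tG$ is the group of similitudes and $u=-1$, so $m=8$ and $r=2$.
\end{description}

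In all cases $A=\langle u\rangle$ is normal in $\tG$, and $u-1$ is invertible on $V$. An element $h\in G$ is called \emph{clean} if the image of $h-1$ is a free direct summand of $V$; the rank of this image is the \emph{drop} of $h$. Both notions depend only on the $\tG$-conjugacy class of the group $\langle h\rangle$.

Let $\Sigma$ be a closed connected oriented surface of genus $\gamma$, and let $B,D\subset\Sigma$ be disjoint finite sets with $B\neq\emptyset$ and $|D|\geq5$. Until the end of Section \ref{dehnsec} we fix a $G$-torsor $P$ on $\Sigma\setminus(B\cup D)$ with the following properties: its monodromy group is $G$, the local monodromy at each point of $D$ generates $A$, and the local monodromy at each point of $B$ is clean. Note that $P/A$ extends to $\Sigma\setminus B$.

Let $W$ be a finite $G$-module on which $u-1$ is invertible. We denote by $\sF_W$ the direct image on $\Sigma$ of the associated local system, and we put
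\[
H(W)=H^1(\Sigma,\sF_W),\qquad M=H(V).
\]
The group $H(W)$ is the parabolic cohomology, that is, the image of $H^1_c$ in $H^1$ on the punctured surface. If $W^\vee$ is the Pontryagin dual of $W$, then $H(W)$ and $H(W^\vee)$ are in perfect Poincar\'e duality (cf.\ \cite{De}, Dualit\'e).

\begin{lem}\label{ranklem}
The $R$-module $M$ is free of rank
\[
n=m(2\gamma-2+|D|)+\sum_{y\in B}(\text{drop at }y),
\]
and $M/MJ=H(V/VJ)$. In Case III, the cup product is a perfect alternating form on $M$.
\end{lem}

\begin{proof}
A triangulation whose vertices include $B\cup D$ yields a cochain complex $K^0\to K^1\to K^2$ computing the cohomology of $\sF_V$. Its terms are sums of copies of $V$ and of the modules $\ker(h-1)$, for the local monodromies $h$. By cleanness these modules are projective, and the reduction of the complex modulo $J$ is the corresponding complex for $V/VJ$. The reduced complex has $H^0=H^2=0$, since $V/VJ$ has neither invariants nor coinvariants under $u$. Therefore $K^0\to K^1$ is split injective and $K^1\to K^2$ is split surjective. So $M$ is projective and commutes with reduction modulo $J$. The Euler characteristic shows that its class in $K_0(R)$ is $n[R]$, hence it is free. In Case III the cup product is skew-symmetric, and it is perfect modulo $J$ by duality.
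\end{proof}

In particular $n\geq3m$, so that Section \ref{gensec} applies.

\subsection{The group generated by Dehn twists}\label{dehnsec}

By a \emph{disc} we mean a closed disc $\Delta\subset\Sigma$ whose boundary avoids $B\cup D$. The Dehn twist along $\partial\Delta$, supported in an inner collar, has a unique lift to $P$ that is the identity outside $\Delta$. Let $T_\Delta\in\GL(M)$ be the resulting automorphism.

\begin{defn}
A disc is \emph{neutral} if it avoids $B$ and $P$ is trivial on its boundary. A \emph{dipole} is a neutral disc containing exactly two points of $D$.
\end{defn}

For each neutral disc $\Delta$ we choose a trivialization of $P$ on $\partial\Delta$. The cycle class of $\partial\Delta$ and the restriction to $\partial\Delta$ then give maps
\[
\alpha_\Delta:W\to H(W),\qquad\beta_\Delta:H(W)\to H^1(\partial\Delta,W)=W .
\]
Up to sign, they are adjoint under Poincar\'e duality. The composite $\beta_\Delta\alpha_{\Delta'}$ is the signed sum, over the points of $\partial\Delta\cap\partial\Delta'$, of the elements of $G$ comparing the two trivializations. It vanishes if $\Delta'=\Delta$ or if the boundaries are disjoint. With a suitable universal choice of the sign of $\alpha_\Delta$, the Picard--Lefschetz formula reads
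\[
T_\Delta=1+\alpha_\Delta\beta_\Delta .
\]

We will use repeatedly that a path between two distinct points of a connected surface is homotopic, with fixed ends, to an embedded arc: one pushes its crossings off one end.

Call an embedded arc in $\Sigma\setminus B$ \emph{good} if it joins two distinct points of $D$, meets $D$ nowhere else, and has a thin neighbourhood that is a dipole. The last condition is automatic if $r=2$. If $r=3$, it says that the two local monodromies are inverse to each other when compared along the arc. This comparison is governed by the character
\[
\varepsilon:\pi_1(\Sigma\setminus B)\to G/A\to\Aut(A)=\{\pm1\},
\]
which is surjective and stays so if disjoint discs are removed from $\Sigma\setminus B$. We can therefore always route an arc so as to obtain either outcome. In particular, good arcs exist.

\begin{lem}\label{linklem}
For every dipole $\Delta_1$ there is a dipole $\Delta_2$ such that $(\alpha_{\Delta_1},\beta_{\Delta_1})$ and $(\alpha_{\Delta_2},\beta_{\Delta_2})$ are linked.
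\end{lem}

\begin{proof}
Up to isotopy, $\Delta_1$ is a thin neighbourhood of a good arc ending at some $y\in D$. Let $\Delta_2$ be a thin neighbourhood of a second good arc that meets the first only in $y$. The two boundaries cross twice, with opposite signs, and $\Delta_1\cap\Delta_2$ is a small disc around $y$. So both mixed composites have the form $\pm g(u^{\pm1}-1)$ with $g\in G$, and they are invertible.
\end{proof}

\begin{lem}\label{spanlem}
Let $\Delta$ be a dipole, and let $\Delta'$ run through the dipoles disjoint from $\Delta$.
\begin{enumerate}
\item In $H(W)$ we have $\ker\beta_\Delta=\sum_{\Delta'}\im\alpha_{\Delta'}$.
\item Every linear map $\lambda':M\to V$ with $\lambda'\alpha_\Delta=0$ is a finite sum $\sum a_{\Delta'}\beta_{\Delta'}$ with $a_{\Delta'}\in\End_R(V)$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) The inclusion $\supseteq$ is clear. The kernel of $\beta_\Delta$ is generated by the images of the groups $H^1_c(Y,\sF_W)$, where $Y$ is one of the two components of $\Sigma\setminus\partial\Delta$. Put $Y^*=Y\setminus(B\cup D)$, and let $Z\subset Y^*$ be a union of small punctured discs around the points of $D\cap Y$. The homology of $Z$ with coefficients in $W$ vanishes, because $u-1$ is invertible. Hence $H^1_c(Y,\sF_W)$ is a quotient of
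\[
H^1_c(Y^*,W)=H_1(Y^*,W)=H_1(Y^*,Z;W).
\]
The noncompact surface $Y\setminus B$ is a thickening of a graph with vertex set $D\cap Y$. So the last group is generated by classes $a\otimes w$, where $w\in W$ and $a$ is an embedded arc or loop in $Y\setminus B$ meeting $D$ exactly in its ends. If $a$ is good, with neighbourhood $\Delta'$, then $\partial\Delta'\otimes w=\pm\, a\otimes(u^{\pm1}-1)w$. The classes carried by $a$ thus make up $\im\alpha_{\Delta'}$.

If $Y$ is the interior of $\Delta$, one good arc suffices, and we obtain $\im\alpha_\Delta$. Pushing $\partial\Delta$ outwards, we see that this is contained in the contribution of $Y=\Sigma\setminus\Delta$. It remains to express any $a$ in $\Sigma\setminus\Delta$ through good arcs in $\Sigma\setminus\Delta$. This surface contains at least three points of $D$. Choose one of them that is not an end of $a$, and join it to an interior point of $a$ by an embedded arc that otherwise avoids $a$, $\Delta$, $B$ and $D$. This writes $a$ as the difference of two arcs with distinct ends. We may therefore assume that $a$ has distinct ends. If $a$ is not good, then $r=3$ and its two local monodromies agree along $a$. We repeat the construction, routing the auxiliary arc so that the third point contributes the inverse monodromy. Then $a$ is the difference of two good arcs.

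(ii) Apply (i) to $W=(V/VJ)^\vee$ and pass to annihilators. We find that in $M/MJ$ the common kernel of the $\beta_{\Delta'}$ is the image of $\alpha_\Delta$, and finitely many $\Delta'$ suffice for this. By Lemma \ref{linklem}, $M/\alpha_\Delta V$ is projective. The map $(\beta_{\Delta'}):M/\alpha_\Delta V\to\prod_{\Delta'}V$ is injective modulo $J$, hence split injective. So $\lambda'$ factors through it.
\end{proof}

The next proposition is the heart of the argument.

\begin{prop}\label{bigprop}
The group $\Gamma$ generated by the $T_\Delta$, for all neutral discs $\Delta$, contains $E_n(R)$ in Cases I and II, and it contains $\Sp(M)$ in Case III.
\end{prop}

\begin{proof}
Let $\Delta,\Delta'$ be disjoint dipoles, with maps $\alpha,\beta$ and $\alpha',\beta'$. The monodromy group of $P$ outside $\Delta\cup\Delta'$ is still $G$. Indeed, it maps onto $G/A$, and it contains $A$ since a fifth point of $D$ remains. Collapse $\Delta$ and $\Delta'$ to points, and extend $P$ over these points by means of the chosen trivializations. For any $g\in G$ there is then a path from the first point to the second with parallel transport $g$, and we may take it to be an embedded arc avoiding $B$ and the remaining points of $D$.

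A thin neighbourhood of $\Delta$, $\Delta'$ and this arc is a neutral disc $\Delta''$. The three boundaries enclose a pair of pants on which $P$ is trivial. In the trivialization coming from $\Delta$ we therefore have
\[
\alpha_{\Delta''}=\alpha+\alpha'g,\qquad\beta_{\Delta''}=\beta+g^{-1}\beta' .
\]
The four composites $\beta\alpha$, $\beta\alpha'$, $\beta'\alpha$ and $\beta'\alpha'$ vanish, so
\[
T_{\Delta''}T_\Delta^{-1}T_{\Delta'}^{-1}=1+\alpha'g\beta+\alpha g^{-1}\beta' .
\]
For the same reason, multiplying such elements amounts to adding the pairs $(g,g^{-1})$. Thus
\begin{equation}\label{eichler}
1+\alpha'a\beta+\alpha a'\beta'\in\Gamma\qquad\text{for all }(a,a')\in\Lambda,
\end{equation}
where $\Lambda\subseteq\End_R(V)\times\End_R(V)$ is the additive span of the $(g,g^{-1})$ with $g\in G$. This span is computed in Lemma \ref{app1}.

In Cases I and II, $\Lambda$ is the full product, so $\Gamma$ contains all $1+\alpha'a\beta$ and all $1+\alpha a'\beta'$. By Lemma \ref{spanlem} (i) and the freeness of $V$, each $\lambda:V\to\ker\beta$ is a sum of maps $\alpha'a$ for varying $\Delta'$. Taking the product of the corresponding elements, we get $1+\lambda\beta\in\Gamma$. In the same way, Lemma \ref{spanlem} (ii) gives $1+\alpha\lambda'\in\Gamma$ whenever $\lambda'\alpha=0$. This holds for every dipole $\Delta$, and we conclude by Lemma \ref{linklem} and Proposition \ref{lincrit}.

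In Case III, $\Lambda$ consists of all $(a,a^*)$, where $a^*$ is the adjoint of $a$. We have $\ker\beta=(\alpha V)^\perp$ by adjointness. The element (\ref{eichler}) is symplectic, and it acts trivially on $\alpha V$ and on $\ker\beta/\alpha V$. The map $M/\ker\beta\to\ker\beta/\alpha V$ that it induces is $\alpha'a\beta$. By Lemma \ref{spanlem} (i), these maps generate all linear maps. We conclude by Lemma \ref{linklem} and Proposition \ref{spcrit}.
\end{proof}

To pass from $E_n(R)$ to $\GL_n(R)$ we use one more kind of twist.

\begin{lem}\label{detlem}
Let $\Delta$ be a disc containing exactly one point of $D$ and exactly one point of $B$. Assume that the local monodromy $g$ at the latter commutes with $A$, and that $g-\zeta$ is invertible for all $\zeta\in A$. Then $[T_\Delta]=[g]^{\pm1}$ in $K_1(R)$.
\end{lem}

\begin{proof}
The monodromy on $\Delta$ is abelian, and along $\partial\Delta$ it is $h=g\zeta$ for a generator $\zeta$ of $A$. Since $h-1$ is invertible, the collar has no cohomology. So $M$ is the direct sum of the compactly supported cohomology groups of the outside and of the inner disc. On the first summand $T_\Delta$ is the identity. Over the inner disc, the lifted twist is the automorphism $h^{\pm1}$ of the local system. As $g-1$ and $\zeta-1$ are invertible, the arc joining the two punctures identifies the second summand with $V$, compatibly with $h$. Hence $[T_\Delta]=[h]^{\pm1}$. Finally $[\zeta]=1$, because $\zeta$ comes from $\SL_m(\Z)=E_m(\Z)$.
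\end{proof}

\subsection{Braids in a complete linear system}\label{braidsec}

Let $C$ be a smooth connected projective complex curve, and let $B\subset C$ be finite. Let $C'\to C$ be either the identity or a connected \'etale double cover with involution $\iota$. Put $X=\Sym^dC'$. Let $\sD\subset X$ be the reduced hypersurface of those divisors whose direct image on $C$ is nonreduced or meets $B$. Its irreducible components consist of the divisors containing a given point above $B$, containing some $2z$, or, for a double cover, containing some $z+\iota z$.

\begin{lem}\label{braidlem}
Let $L$ be a line bundle on $C'$ of degree $d\geq2\,\mathrm{genus}(C')+4$. Then the image of $\pi_1(|L|\setminus\sD)\to\pi_1(X\setminus\sD)$ contains every loop that is contractible in $X$.
\end{lem}

\begin{proof}
Every effective divisor of degree $e\leq4$ imposes $e$ independent conditions on $|L|$. Consider the divisors on $C'$ whose direct image has one of the forms
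\[
b+b',\qquad b+2y,\qquad 3y,\qquad 2y+2y'\qquad(b,b'\in B,\ y,y'\in C).
\]
Those of degree $e$ form families of dimension $e-2$, so the members of $|L|$ containing one of them have codimension at least two. Any other member of $|L|\cap\sD$ has a single degenerate part $D_0$, of degree $e\leq2$. Near this member, $X$ is a product $\Sym^eC'\times\Sym^{d-e}C'$, and $\sD$ is the inverse image of a smooth hypersurface in the first factor. The projection of $|L|$ to that factor is a submersion, since $H^0(L)\to H^0(L|_{D_0})$ is surjective. Hence a general line $l\subset|L|$ meets $\sD$ transversally in smooth points. It meets every component of $\sD$, since each of them meets $|L|$.

The variety $X$ is a projective bundle over $\mathrm{Pic}^d(C')$. Consider the pairs consisting of a line in a fibre, transversal to $\sD$, and a point of this line outside $\sD$. They form a nonempty Zariski open subset $\Omega$ of a projective bundle over $X\setminus\sD$, so $\pi_1(\Omega)\to\pi_1(X\setminus\sD)$ is surjective. Forgetting the point makes $\Omega$ a topological fibre bundle with fibre $l\setminus\sD$. The image of $\pi_1(l\setminus\sD)$ in $\pi_1(X\setminus\sD)$ is therefore a normal subgroup. It contains a meridian of each component of $\sD$, and these meridians normally generate the kernel of $\pi_1(X\setminus\sD)\to\pi_1(X)$.
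\end{proof}

\section{Existence of families of covers}\label{existsec}

Let $k$ be a subfield of $\C$, with absolute Galois group $G_k$. We keep the three cases of Section \ref{coeffsec}. In Case III we fix in addition a continuous character $\theta:G_k\to R^\times$. Let $\chi:G_k\to R^\times$ be the cyclotomic character modulo the characteristic of $R$.

\subsection{Covers with prescribed local behaviour}

\begin{lem}\label{curvelem}
Let $H$ be a finite group, let $k_1,\dots,k_s$ be finite extensions of $k$, and let $P_i$ be an $H$-torsor over $k_i((t))$. There exist a smooth projective geometrically connected curve over $k$, an $H$-torsor on a dense open subset with geometric monodromy group $H$, and $s$ distinct closed points at which the completed field is $k_i((t))$ and the torsor is $P_i$.
\end{lem}

\begin{proof}
Embed $H$ in a symmetric group $S_N$, so that $P_i$ defines an \'etale algebra of degree $N$ over $k_i((t))$. Choose distinct places of $k(t)$ with residue fields $k_i$. At further places, choose \'etale algebras of degree $N$ whose inertia generators exhaust all cycle types in $S_N$. By weak approximation and Krasner's lemma, some polynomial over $k(t)$ induces all these algebras. Its geometric Galois group meets every conjugacy class of $S_N$ and hence equals $S_N$. Let $Y\to\mathbb P^1_k$ be the corresponding $S_N$-cover. At the $i$-th place it is induced from $P_i$. So $Y/H$ has a $k_i((t))$-point above this place at which the $H$-cover $Y\to Y/H$ has fibre $P_i$.
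\end{proof}

Let $x\in G$ be the elementary matrix $e_{12}(1)$ in Cases I and II, and let $x=\diag(e_{12}(1),e_{21}(-1))$ in Case III. It is unipotent, it commutes with $A$, and it is clean of drop
\[
\kappa=1\ \text{ in Case I},\qquad\kappa=2\ \text{ in Cases II and III}.
\]
In Cases I and II, Lemma \ref{app2} provides for each $b\in R^\times$ an element $g_b\in G$ that commutes with $A$, has class $[b]$ in $K_1(R)$, and is such that $g_b-\zeta$ is invertible for all $\zeta\in A$. It is clean of drop $m$. In Case III no elements $g_b$ are used.

Consider a smooth projective geometrically connected curve $C/k$, a finite closed subset $B$, and a $\tG$-torsor $P$ on $U=C\setminus B$, subject to the following conditions.
\begin{enumerate}
\item The geometric monodromy group of $P$ is $G$. In Case III, the multiplier character $\pi_1(U)\to\tG\to R^\times$ is $\theta\chi$.
\item The inertia group at each geometric point of $B$ is $\tG$-conjugate to $\langle x\rangle$ or to some $\langle g_b\rangle$, and each $g_b$ occurs as a local monodromy on $C(\C)$.
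\end{enumerate}
The conjugation action of $\tG$ on $A$ defines a locally constant sheaf $\sA$ on $U$, which acts on $P$ by automorphisms. If $r=2$, then $\sA=\mu_2$, and we put $C'=C$. If $r=3$, we let $C'\to C$ be the double cover classifying isomorphisms $\mu_3\cong\sA$. It is geometrically connected by (i) and \'etale by (ii).

\begin{defn}
Such a triple $(C,B,P)$ is \emph{admissible} if there are points $c_1,\dots,c_{mr}\in C'(k)$ lying over distinct points of $B$ with inertia group conjugate to $\langle x\rangle$.
\end{defn}

\begin{prop}\label{admprop}
Admissible triples exist.
\end{prop}

\begin{proof}
Put $\delta=\diag(\chi,1,1,1)$, and define a homomorphism $\varphi:G_k\to\tG$ as follows. In Case I let $\varphi=\delta$. In Case II let $\varphi(\sigma)$ be $\delta(\sigma)$ or $\delta(\sigma)\tau$, according as $\sigma$ fixes the cube roots of unity or not. In Case III let $\varphi=\diag(\delta,\theta\chi\,\delta^{-1})$, which has multiplier $\theta\chi$. In every case
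\[
\varphi(\sigma)\,x\,\varphi(\sigma)^{-1}=x^{\chi(\sigma)},
\]
and $G_k$ acts on $A$ through $\varphi$ as it acts on $\mu_r$. The absolute Galois group of $k((t))$ is $\widehat\Z(1)\rtimes G_k$, so $x$ and $\varphi$ define a $\tG$-torsor over $k((t))$ with inertia group $\langle x\rangle$. We take $mr$ copies of it. In Cases I and II we add, for each $b$, a Kummer torsor over $k(\mu_{|G|})((t))$ with local monodromy $g_b$.

Lemma \ref{curvelem} gives a curve with a $\tG$-torsor and with marked points realizing these local torsors. In Case III, the quotient of the multiplier character by $\theta\chi$ defines a geometrically connected cover in which the marked points split completely. We replace the curve by this cover and lift each marked point. Now (i) holds in all cases.

It remains to remove the unmarked branch points. Choose a rational function $h$ with value $1$ at the marked points and with a simple zero at each unmarked branch point and at one further point. Let $C$ be the cover given by $z^{|G|}=h$, and let $B$ be the inverse image of the marked points. This cover is totally ramified at a point where the torsor is unramified. So $C$ is geometrically connected and (i) is preserved. By Abhyankar's lemma, the torsor extends to $C\setminus B$. The cover is \'etale over the marked points, which gives (ii). Over each marked point, the point $z=1$ has the same completed field. At the $mr$ rational points so obtained, $\sA$ and $\mu_r$ are isomorphic over the completed field, so these points lift to $C'(k)$.
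\end{proof}

\subsection{Adding moving branch points}

Fix an admissible triple. For $0\leq j<mr$ and a large integer $e$, consider the line bundle
\[
L=\mathcal O_{C'}(re\,c_{mr}-c_1-\dots-c_j)
\]
of degree $d=re-j$. We assume that $d\geq 2\,\mathrm{genus}(C')+5$. Let $T$ be the open subset of the affine space $H^0(C',L)$ formed by the nonzero sections whose divisor lies outside the hypersurface $\sD$ of Section \ref{braidsec}. For $f\in T$, let $D_f\subset U$ be the direct image of this divisor; it consists of $d$ distinct points. Let $\sU\subset T\times U$ be the complement of the family of the $D_f$.

We regard sections of $L$ as rational functions on $C'$. The tautological function $f$ is then a unit on the inverse image of $\sU$ in $T\times C'$. Its $r$-th roots form a torsor under $\mu_r$, which over $C'$ is identified with $\sA$. The trace along $C'\to C$ turns it into an $\sA$-torsor on $\sU$. Twisting $P$ by this $\sA$-torsor, we obtain a $\tG$-torsor $\sP$ on $\sU$, and
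\begin{equation}\label{modA}
\sP/A\ \text{ is the pullback of }\ P/A .
\end{equation}

Let $f\in T(\C)$. Twisting changes the local monodromy only below the points where the order of $f$ is prime to $r$. At each point of $D_f$, the new local monodromy generates $A$. Below $c_1,\dots,c_j$, it is the product of a unipotent element with a commuting generator of $A$, so it is clean of drop $m$. At the other points of $B$ it is unchanged. Together with (\ref{modA}), this shows that $\sP_f$ has monodromy group $G$. A connected component of $\sP_f$ is thus a $G$-torsor as in Section \ref{coeffsec}, with $\Sigma=C(\C)$ and $D=D_f$. By Lemma \ref{ranklem}, the module $M$ is free of rank
\begin{equation}\label{rank}
n=n_1+mre-\kappa j,
\end{equation}
where $n_1$ is a multiple of $\kappa$ that depends only on $(C,B,P)$.

Let $\sV$ be the sheaf of $R$-modules on $\sU$ associated with $\sP$ and $V$, and let $p:\sU\to T$ be the projection. Since $\sU$ is the complement in $T\times C$ of a divisor that is finite \'etale over $T$, and since $k$ has characteristic zero, the image of $R^1p_!\sV\to R^1p_*\sV$ is locally constant with fibre $M$ at $f$. It defines a representation
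\[
\rho:\pi_1(T,f)\longrightarrow\GL(M).
\]
By the comparison theorem, the image $\Gamma$ of the geometric fundamental group is the topological monodromy group over $T(\C)$. In Case III, the form on $\sV$ takes values in $R(\theta\chi)$, so the cup product on $M$ takes values in $H^2(C_{\bar k},R(\theta\chi))=R(\theta)$. Hence $\rho$ lands in $\GSp(M)$ and has multiplier $\theta$.

\subsection{Existence of families with big monodromy}

\begin{lem}\label{reallem}
If a disc $\Delta\subset C(\C)$ contains at most one point of $B$, then $T_\Delta\in\Gamma$.
\end{lem}

\begin{proof}
The Dehn twist is the end of an isotopy that is supported in $\Delta$, fixes $B$, and rotates the inner disc once. This isotopy moves $D_f$ through a pure braid. As $C'\to C$ is trivial over $\Delta$, the braid lifts to a loop in $X\setminus\sD$ that is based at the divisor of $f$ and is contractible in $X$. By Lemma \ref{braidlem}, this loop is homotopic to one in $|L|\setminus\sD$, and the latter lifts to a loop $(f_s)$ in $T(\C)$.

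By isotopy extension, we may deform the rotation, keeping its two ends fixed, into an isotopy $(\Phi_s)$ that fixes $B$ and satisfies $\Phi_s(D_f)=D_{f_s}$. Parallel transport in $\sP$ along the paths $s\mapsto(f_s,\Phi_s(y))$ defines a lift of the Dehn twist $\Phi_1$. This lift induces the monodromy of the loop $(f_s)$ on $M$.

For $y\notin\Delta$, the loop $s\mapsto\Phi_s(y)$ is contractible in $U(\C)$. By (\ref{modA}), our lift is therefore given outside $\Delta$ by a section of $\sA$. If $r=3$, this section is trivial, since $\sA$ has nontrivial monodromy outside $\Delta$; so the loop acts as $T_\Delta$. If $r=2$, the loop acts as $\pm T_\Delta$. In that case $-1\in\Gamma$, as one sees from the loop $s\mapsto\exp(2\pi is)f$.
\end{proof}

\begin{thm}\label{familythm}
For every sufficiently large multiple $n$ of $\kappa$, there exist a dense open subset $T$ of an affine space over $k$ and a representation $\rho:\pi_1(T)\to\GL_n(R)$ with the following property.
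\begin{enumerate}
\item In Cases I and II, the geometric monodromy group of $\rho$ is $\GL_n(R)$.
\item In Case III, $\rho$ takes values in $\GSp_n(R)$, its multiplier is $\theta$, and its geometric monodromy group is $\Sp_n(R)$.
\end{enumerate}
\end{thm}

\begin{proof}
Choose an admissible triple by Proposition \ref{admprop}. Since $\kappa$ divides $n_1$ and $mr$, every large multiple of $\kappa$ has the form (\ref{rank}) with $e$ large and $0\leq j<mr$. Let $T$, $\rho$ and $\Gamma$ be as above. By Lemma \ref{reallem} and Proposition \ref{bigprop}, $\Gamma$ contains $E_n(R)$ in Cases I and II, and it contains $\Sp(M)$ in Case III. This proves (ii), since the multiplier is geometrically trivial.

In Cases I and II, let $b\in R^\times$. Choose a disc containing exactly one point of $D_f$ and exactly one point of $B$, the latter with local monodromy $g_b$. By Lemmas \ref{reallem} and \ref{detlem}, the image of $\Gamma$ in $K_1(R)$ contains $[b]$. Now Theorem \ref{kthm} gives $\Gamma=\GL_n(R)$.
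\end{proof}

\section{Proof of the main result}\label{proofsec}

We need three standard facts (cf.\ \cite{Se} Chap.\ 4 and \cite{FJ} Chap.\ 16). The Galois group of a regular extension of $\Q(t_1,\dots,t_s)$ is regular over $\Q$. Consequently, a direct product of regular groups is regular. Finally, every finite abelian group is regular over $\Q$.

\begin{proof}[Proof of Theorem \ref{mainthm}]
(i) The ring $R$ is the product of its odd part and its $2$-primary part, so it suffices to treat Cases I and II. Apply Theorem \ref{familythm} with $k=\Q$. The function field of $T$ is purely transcendental over $\Q$, and the arithmetic and geometric images of $\rho$ both equal $\GL_n(R)$. The kernel of $\rho$ therefore cuts out a regular extension with this group. We obtain all large $n$ in Case I and all large even $n$ in Case II.

(ii) The group $H$ consists of the similitudes whose multiplier lies in a certain subgroup $\Theta\subseteq R^\times$. Put $k=\Q(t)$, embedded in $\C$, and let $\theta:G_k\to\Theta$ be the character of a regular $\Theta$-extension. Apply Theorem \ref{familythm} in Case III and in rank $2n$. The function field $F=k(T)$ is purely transcendental over $\Q$, and $\rho(G_F)\subseteq H$. The image of the absolute Galois group of $F\overline\Q$ contains $\Sp_{2n}(R)$. Its multipliers fill $\Theta$, because $\theta$ remains surjective over $\overline\Q(t)$. So this image is $H$, and the kernel of $\rho$ cuts out a regular $H$-extension of $F$. As there are only finitely many $\Theta$, one $n_0$ serves for all of them.
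\end{proof}

Over a number field, the multiplier can be prescribed at will.

\begin{thm}
Let $K$ be a number field, let $R$ be a finite commutative ring of odd order, and let $\theta:G_K\to R^\times$ be a continuous character. For all large $n$ there are infinitely many representations $G_K\to\GSp_{2n}(R)$, with pairwise distinct kernels, whose multiplier is $\theta$ and whose image contains $\Sp_{2n}(R)$.
\end{thm}

\begin{proof}
Apply Hilbert's irreducibility theorem to the family of Theorem \ref{familythm} (ii) for $k=K$.
\end{proof}

\begin{rem}
All these representations come from abelian varieties. For $f\in T(k)$, let $Y$ be the smooth projective curve containing $\sP_f$. Since $A$ is normal in $G$ and $u-1$ is invertible on $V$, we have $H^1(G,V)=0$. Pullback therefore embeds $M$ as a Galois module in $H^1(Y_{\bar k},V)$, with $V$ constant. The latter module is $\Hom(\mathrm{Alb}(Y)[c],V)$, where $c$ is the characteristic of $R$.
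\end{rem}

\begin{rem}
We leave open whether the curve $C$ and the function $f$ can be chosen so that the resulting extensions of $\Q$ are tamely ramified. We also do not know whether $n_0$ can be taken independent of $R$. For rings of even order, the construction gives neither the symplectic groups nor $\GL_n(R)$ with $n$ odd.
\end{rem}

\section{Appendix}

We prove the two statements on matrices that were used above. The notation is that of Section \ref{coeffsec}. Put $S=R[\omega]$ in Case II and $S=R$ otherwise.

\begin{lem}\label{app1}
Let $\Lambda$ be the additive span of the pairs $(g,g^{-1})$ with $g\in G$. In Cases I and II, $\Lambda=\End_R(V)\times\End_R(V)$. In Case III, $\Lambda=\{(a,a^*):a\in\End_R(V)\}$.
\end{lem}

\begin{proof}
The span of the $(g,g^{-1})$ with $g\in\GL_4(S)$ is a subring of $M_4(S)\times M_4(S)^{\mathrm{op}}$. Write $E_{ij}$ for the matrix units. Subtracting the identity from the pair given by an elementary matrix, we see that this subring contains $(sE_{ij},-sE_{ij})$ for $s\in S$ and $i\neq j$. For distinct $i,j,l$ we have
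\[
(sE_{ij},-sE_{ij})\cdot(E_{jl},-E_{jl})=(sE_{ij}E_{jl},\,sE_{jl}E_{ij})=(sE_{il},0).
\]
Sums of products of these elements give $M_4(S)\times0$. We then obtain all $(0,sE_{ij})$ as well, so the subring is the full product. This settles Case I.

In Case II, $\omega-\omega^2$ is invertible. Hence every $R$-linear endomorphism $a$ of $V$ is the sum of an $S$-linear and an antilinear one, the former being $(\omega-\omega^2)^{-1}(a\omega-\omega^2a)$. Thus $\End_R(V)=M_4(S)\oplus M_4(S)\tau$, and it suffices to multiply by $(\tau,\tau)\in\Lambda$.

In Case III we have $g^{-1}=g^*$, so we must show that $G$ spans $\End_R(V)$. By the first paragraph, the elements $\diag(g,{}^tg^{-1})$ with $g\in\GL_4(R)$ span all block diagonal matrices. Multiplication by the isometry that interchanges the two summands of $V$ gives the remaining blocks.
\end{proof}

\begin{lem}\label{app2}
In Cases I and II, for each $b\in R^\times$ there exists $g_b\in\GL_4(S)$ such that $g_b-\zeta$ is invertible for all $\zeta\in A$, and such that the automorphism $g_b$ of the $R$-module $V$ has class $[b]$ in $K_1(R)$.
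\end{lem}

\begin{proof}
Replacing $R$ by the subring generated by $b$, we may assume that $R$ is commutative. Then $S$ is a finite \'etale $R$-algebra. The norm $S^\times\to R^\times$ is surjective: this is true over the finite residue fields, and it lifts because the norm map is smooth. Choose $s\in S^\times$ of norm $b$, and let $g_b$ be the companion matrix of the monic quartic
\[
q(t)=(t^r-1)(t^{4-r}+1-s)+1 .
\]
For $\zeta\in A$ we have $\det_S(\zeta-g_b)=q(\zeta)=1$. Moreover $\det_S(g_b)=q(0)=s$, so $\det_R(g_b)=b$. Theorem \ref{kthm} gives $[g_b]=[b]$.
\end{proof}

\end{document}
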